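\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathfrak A}
\newcommand{\var}{\operatorname{var}}
\newcommand{\wwr}{\wr\!\wr}

\begin{document}

\title{Constructions of finitely presented solvable groups\\ of large Fitting length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finitely presented solvable group of derived length $3$ that is not nilpotent-by-nilpotent-by-finite. More generally, for every $d$ we construct a finitely presented solvable group in which every subgroup of finite index has Fitting length at least $d$. We also show that a finitely presented solvable group can have an infinite chief factor and a maximal subgroup of infinite index.
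\end{abstract}

\section{Introduction}

Every countable solvable group is a subgroup of a $2$-generated solvable group \cite{NN59}, so finite generation puts no restriction on the subgroups of a solvable group. Finitely presented solvable groups are much harder to come by. The metabelian ones are well understood: Baumslag \cite{Ba73} and Remeslennikov \cite{Re73} embedded every finitely generated metabelian group in one of them, and Bieri and Strebel \cite{BS80} characterized them. The examples of Abels \cite{Ab79}, and those of Kharlampovich \cite{Kh81} with unsolvable word problem, are not metabelian, but they are nilpotent-by-abelian. For background, see \cite{St84} and \cite{LR04}.

Robinson and Strebel \cite{RS82} showed that a finitely presented solvable group need not be nilpotent-by-abelian-by-finite. In the opposite direction, Brookes, Roseblade and Wilson \cite{BRW97} proved that finitely presented abelian-by-polycyclic groups are nilpotent-by-nilpotent-by-finite. To our knowledge, all finitely presented solvable groups constructed so far have this last property, and the following question has remained open.

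\begin{question}\label{q1}
Is every finitely presented solvable group nilpotent-by-nilpotent-by-finite? If not, is there at least a number $h$ such that every finitely presented solvable group has a subgroup of finite index of Fitting length at most $h$?
\end{question}

We answer both parts in the negative.

For the first part, we give an explicit abelian-by-metabelian example (Corollary \ref{cor:three}). Its derived length is $3$, the least possible, and it contains $\Z/11\wr(\Z/5\wr\Z)$. It shows that ``polycyclic'' cannot be replaced by ``metabelian'' in the theorem of \cite{BRW97}. For the second part, we produce for every $d$ a finitely presented solvable group in which each subgroup of finite index generates a variety containing all solvable groups of derived length at most $d$ (Corollary \ref{cor:all}).

The starting point is the embedding construction of Grigorchuk, Kravchenko and Olshanskii \cite[Lemma 3.6]{GKO}, which develops ideas of B.~H.~Neumann and H.~Neumann \cite{NN59} and of P.~Hall \cite{Ha74}. There a group $F$ is enlarged to a subgroup of an unrestricted wreath product, generated by the shift and by some $F$-valued step functions. As the functions take finitely many values, each finitely generated subgroup of the base lies in a finite power of $F$. Functions with smaller support are cut out by commutators, and the construction can be repeated.

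We arrange for such a construction to respect finite presentability as well as solvability. Step functions are replaced by locally constant functions on a compact vector space $Y$, and the shift by a finitely presented metabelian group. This group contains the linear functions on $Y$, and commutators with them cut out the supports. It also contains the \emph{quadratic} functions on $Y$, and this is the new point. They act independently on the two sides of a cut, so that finitely many commutation relations imply all the others. The space $Y$ is dual to a ring of the kind used in \cite{Ba73} and \cite{BNW08}, and the induction on a Euclidean norm in Lemma \ref{lem:key} is modelled on \cite{BS80}.

A related problem of Baumslag and Remeslennikov (see \cite{BMS02}) is not settled here.

\begin{question}\label{q2}
Does a non-cyclic finitely generated free solvable group of derived length $3$ embed in a finitely presented solvable group?
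\end{question}

Our results do show that neither the Fitting length nor the laws of finitely presented solvable groups can give an obstruction. In the last section we discuss chief factors and maximal subgroups.

\section{Preliminaries}\label{sec:prel}

The \emph{Fitting length} of a solvable group is the least length of a normal series with nilpotent factors. Groups of Fitting length at most $2$ are called \emph{metanilpotent}. We write $\var(F)$ for the variety generated by a group $F$ and $\A$ for the variety of abelian groups. The product $\mathfrak U\mathfrak V$ of two varieties consists of the extensions of a group in $\mathfrak U$ by a group in $\mathfrak V$. Thus $\A^d$ is the variety of solvable groups of derived length at most $d$. Restricted and unrestricted wreath products are denoted by $\wr$ and $\wwr$, and ${}^gh$ stands for $ghg^{-1}$.

We use three known results.

\begin{enumerate}[label=(\Roman*)]
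\item\label{BS} \cite{BS80} Let $T$ be a finitely generated abelian group and $U$ a finitely generated $\Z T$-module. For a homomorphism $\chi\colon T\to\mathbf R$, let $T_\chi$ be the monoid $\{\tau\mid\chi(\tau)\ge0\}$. If, for every $\chi\neq0$, the module $U$ is finitely generated over $\Z T_\chi$ or over $\Z T_{-\chi}$, then $U\rtimes T$ is finitely presented.
\item\label{VSP} \cite[Theorem A]{BHMS13} A subgroup of a direct product of finitely many finitely presented groups is finitely presented if it projects onto the product of every two factors.
\item\label{VAR} \cite[Chapter 2]{N67} For every group $F$, we have $\var(F\wr\Z)=\var(F)\A$.
\end{enumerate}

Throughout, $p\ge5$ is a prime and $k=\mathbf F_p$. We also fix a prime $q\equiv1\pmod p$ and an element $\zeta\in\mathbf F_q^\times$ of order $p$. For example, one can take $p=5$, $q=11$, $\zeta=3$.

Consider the following elements of $k[x]$:
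\[
t_0=1,\quad t_1=x,\quad t_2=x-1,\quad t_3=x-2,\quad t_4=x-3.
\]
Any two of them form a basis of $k+kx$. Let $R=k[x,t_1^{-1},\dots,t_4^{-1}]$, and let $T\cong\Z^4$ be the subgroup of $R^\times$ generated by $t_1,\dots,t_4$. Note that $T$ spans $R$ over $k$.

Let $Y=\operatorname{Hom}_k(R,k)$, with the topology of pointwise convergence. This is an uncountable compact space, on which $T$ acts by $(\tau y)(r)=y(\tau^{-1}r)$. If $\tau\ne1$, the ring $R/(\tau-1)R$ is finite, so $\tau$ has finitely many fixed points. Hence
\begin{equation}\label{eq:free}
\text{only countably many points of $Y$ have a non-trivial stabilizer in $T$.}
\end{equation}

For $r\in R$, let $[r]\colon Y\to k$ be the function $y\mapsto y(r)$, and put $N=\{[r]\mid r\in R\}$. The group $T$ acts on functions by $(\tau f)(y)=f(\tau^{-1}y)$, so that $\tau[r]=[\tau r]$. We call the functions $[\tau]$, $\tau\in T$, the \emph{coordinates}; they span $N$. Elements of $k$ are regarded as constant functions on $Y$, and functions are multiplied pointwise. (The coordinate $[1]$ is not a constant.) Let
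\[
U=k+N+N\cdot N
\]
be the additive group of functions spanned by the constants, the elements of $N$, and the products of two elements of $N$. Set $K=U\rtimes T$.

\begin{prop}\label{prop:K}
The metabelian group $K$ is finitely presented.
\end{prop}

\begin{proof}
The $T$-module $U$ is a quotient of $k\oplus R\oplus(R\otimes_kR)$, with the diagonal action on the last summand. The module $R$ is cyclic. View $R\otimes_kR$ as a ring of rational functions in $x_1,x_2$. Then $t_i$ acts as multiplication by $g_i=t_i(x_1)t_i(x_2)$. By the Vandermonde determinant, any three of $g_0,\dots,g_4$ form a basis of the span of $1$, $x_1+x_2$, $x_1x_2$. So the image of $kT$ in $R\otimes_kR$ is the subring $\Lambda$ generated by $x_1+x_2$, $x_1x_2$ and the $g_i^{-1}$. As $R\otimes_kR=\Lambda+\Lambda x_1$, the module $U$ is finitely generated.

Let $\chi\colon T\to\mathbf R$ be a non-zero homomorphism. The five numbers $\chi(t_i)$ are not all equal. If fewer than three of them exceed their minimum, then at least three are below their maximum. Replacing $\chi$ by $-\chi$ if necessary, we find an index $j$ and three indices $i$ with $\chi(t_i)>\chi(t_j)$. Now $t_j$ is a linear combination of these $t_i$, and $g_j$ is a linear combination of these $g_i$. Hence, on each of $R$ and $R\otimes_kR$, the identity operator is a linear combination of the elements $t_it_j^{-1}$, on which $\chi$ is positive. Taking powers of this relation, we see that every $\tau\in T$ acts as a linear combination of elements of $T_\chi$. Thus all three summands are finitely generated over $\Z T_\chi$, and \ref{BS} applies.
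\end{proof}

Let $F$ be a group with an automorphism $\alpha$ such that $\alpha^p=1$. Denote by $\C(F)$ the group of locally constant functions $Y\to F$, and identify $F$ with the subgroup of constant functions. The group $K$ acts on $\C(F)$ by
\[
({}^uf)(y)=\alpha^{u(y)}(f(y)),\qquad({}^\tau f)(y)=f(\tau^{-1}y)\qquad(u\in U,\ \tau\in T).
\]
We set
\[
G(F)=\C(F)\rtimes K.
\]

For a clopen set $X\subset Y$, let $F_X\le\C(F)$ consist of the functions that are constant on $X$ and trivial elsewhere. For a finite-dimensional subspace $V\subset N$, the \emph{atoms} of $V$ are the fibres of the evaluation map from $Y$ onto the dual space of $V$. Let $\C_V$ be the direct product of the groups $F_X$ over the atoms $X$ of $V$. By compactness, $\C(F)$ is the directed union of the groups $\C_V$.

\begin{defn}\label{def:adm}
The pair $(F,\alpha)$ is \emph{admissible} if the direct power $F^k=\prod_{a\in k}F$ is generated by the \emph{twisted diagonals}
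\[
\big(\alpha^{ja}(f)\big)_{a\in k},\qquad f\in F,\ j\in k.
\]
\end{defn}

The basic example is $F=\Z/q$, with $\alpha$ the multiplication by $\zeta$. It is admissible because the matrix $(\zeta^{ja})_{j,a\in k}$ is invertible over $\mathbf F_q$. Whenever we take $F=\Z/q$, this is the automorphism we mean.

\begin{lem}\label{lem:gen}
Let $(F,\alpha)$ be admissible, let $V'\subset V$ be finite-dimensional subspaces of $N$, and let $X$ be an atom of $V'$. The $V$-conjugates of $F_X$ generate the group of all functions in $\C_V$ supported in $X$. In particular, the $V$-conjugates of $F$ generate $\C_V$.
\end{lem}

\begin{proof}
Suppose that $V=V'\oplus kn$. Then $X$ splits into the $p$ atoms $X\cap\{n=a\}$, $a\in k$, and the conjugates of the elements of $F_X$ by the $jn$ are exactly the twisted diagonals. The general case follows by induction on $\dim V/V'$.
\end{proof}

\section{The main construction}\label{sec:main}

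We show that $G(F)$ differs from a finitely presented group only by an abelian kernel.

\begin{thm}\label{thm:main}
Let $(F,\alpha)$ be admissible, with $F$ finitely presented. There are a finitely presented group $\Gamma(F)$ and an epimorphism $\pi\colon\Gamma(F)\to G(F)$ whose kernel is central in $\pi^{-1}(\C(F))$. If $F=\Z/q$, then $\pi$ is an isomorphism.
\end{thm}

\begin{cor}\label{cor:three}
The group $G(\Z/q)$ is finitely presented and solvable of derived length $3$. It contains $\Z/q\wr(\Z/p\wr\Z)$, and none of its subgroups of finite index is metanilpotent.
\end{cor}

We first define $\Gamma=\Gamma(F)$. Let $V_0\subset N$ be the span of $[1]$ and $[x]$, and let $U_0=k+V_0+V_0\cdot V_0$. This is a finite subgroup of $U$ which normalizes $\C_{V_0}\cong F^{p^2}$. Let $\Gamma$ be the quotient of the amalgamated product
\[
K*_{U_0}(\C_{V_0}\rtimes U_0)
\]
by the relations saying that $T$ commutes with the group $F\le\C_{V_0}$ of constant functions. Since $K$ and $F$ are finitely presented and $T$ is finitely generated, $\Gamma$ is finitely presented. There is a natural homomorphism $\pi\colon\Gamma\to G(F)$, which is onto by Lemma \ref{lem:gen}. It is injective on $K$ and on $\C_{V_0}\rtimes U_0$, and we regard these as subgroups of $\Gamma$.

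For a subspace $V\subset N$, let $H_V\le\Gamma$ be generated by the $V$-conjugates of $F$, and put $H=H_N$. By Lemma \ref{lem:gen}, $H_{V_0}=\C_{V_0}$. Call the subspaces $\tau V_0$, $\tau\in T$, the \emph{windows}. As $T$ centralizes $F$, we have $H_{\tau V_0}={}^\tau H_{V_0}$. Therefore, for every window $V$,
\begin{equation}\label{eq:window}
\begin{gathered}
\text{$H_V$ is normalized by $k+V+V\cdot V$,}\\
\text{and $\pi$ maps $H_V$ isomorphically onto $\C_V$.}
\end{gathered}
\end{equation}

Every coordinate $e$ lies in a window, so $\pi$ maps $H_{ke}$ isomorphically onto $\C_{ke}$. For $a\in k$, let $F(e,a)$ be the subgroup of $H_{ke}$ that corresponds to $F_{\{e=a\}}$. Let $H(e,a)$ be generated by the $N$-conjugates of $F(e,a)$. For each coordinate $e$, the following properties follow from the definitions and \eqref{eq:window}.

\begin{enumerate}[label=(\alph*)]
\item\label{pa} The subgroups $H(e,a)$, $a\in k$, generate $H$, and each of them is normalized by $k+N$.
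\item\label{pb} The subgroups $F(e,a)$ and $F(e,b)$ commute if $a\ne b$.
\item\label{pc} The element $e-a$ of $U$ centralizes $F(e,a)$. So does $(e-a)n$, if $n$ lies in a window containing $e$.
\item\label{pd} An element of $U$ that centralizes $F(e,a)$ centralizes $H(e,a)$, because $U$ is abelian.
\end{enumerate}

The next lemma removes the restriction on $n$ in \ref{pc}. It is the heart of the proof.

\begin{lem}\label{lem:key}
For every coordinate $e$, every $a\in k$ and every $\ell\in k+N$, the element $(e-a)\ell$ of $U$ centralizes $H(e,a)$.
\end{lem}

\begin{proof}
Let $Z(e)$ be the set of those $n\in N$ for which $(e-a)n$ centralizes $F(e,a)$ for all $a\in k$. It is a subspace of $N$, and $Z(\tau e)=\tau Z(e)$ for $\tau\in T$. By \ref{pc} and \ref{pd}, it suffices to show that $Z([1])=N$.

\emph{First step.} Let $e,e',e''$ be coordinates in a window $V$, such that $e',e''$ form a basis of $V$. We claim that
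\begin{equation}\label{eq:meet}
Z(e')\cap Z(e'')\subset Z(e).
\end{equation}
Write $e=\lambda e'+\mu e''$, and fix $a\in k$ and $n\in Z(e')\cap Z(e'')$. The set $\{e=a\}$ is the union of the atoms $X=\{e'=a',\,e''=a''\}$ with $\lambda a'+\mu a''=a$. So $F(e,a)$ lies in the product of the corresponding subgroups $F(X)\le H_V$, where $\pi(F(X))=F_X$. By \eqref{eq:window} and Lemma \ref{lem:gen}, the subgroup $F(X)$ lies in both $H(e',a')$ and $H(e'',a'')$. By \ref{pd}, it is therefore centralized by
\[
\lambda(e'-a')n+\mu(e''-a'')n=(e-a)n.
\]
This proves \eqref{eq:meet}.

\emph{Second step.} Let $\Theta=\{\tau\in T\mid[\tau]\in Z([1])\}$. Note that $[\tau]\in Z([\sigma])$ if and only if $\tau\sigma^{-1}\in\Theta$. The window $t_i^{-1}V_0$ contains all the coordinates $[t_jt_i^{-1}]$, among them $[1]$, and any two of these form a basis of it. Hence, for distinct $i,j,l\in\{0,\dots,4\}$ and $\tau\in T$:
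\begin{enumerate}[label=(\roman*)]
\item\label{r1} $1\in\Theta$ and $t_jt_i^{-1}\in\Theta$;
\item\label{r2} if $\tau t_jt_i^{-1}\in\Theta$ and $\tau t_lt_i^{-1}\in\Theta$, then $\tau\in\Theta$;
\item\label{r3} if $\tau t_it_j^{-1}\in\Theta$ and $\tau t_it_l^{-1}\in\Theta$, then $\tau\in\Theta$.
\end{enumerate}
Indeed, \ref{r1} follows from \ref{pc}. Statement \ref{r2} holds because $[\tau]$ is a linear combination of $[\tau t_jt_i^{-1}]$ and $[\tau t_lt_i^{-1}]$. Statement \ref{r3} is \eqref{eq:meet} for $e=[1]$, $e'=[t_jt_i^{-1}]$ and $e''=[t_lt_i^{-1}]$.

\emph{Third step.} Since $t_0=1$, each $\tau\in T$ can be written uniquely as $t_0^{m_0}\cdots t_4^{m_4}$ with $m_0+\dots+m_4=0$. Call $\sum m_i^2$ the norm of $\tau$. Multiplication by $t_jt_i^{-1}$, $j\neq i$, changes the norm by $2(m_j-m_i+1)$, so it decreases the norm exactly when $m_i\ge m_j+2$.

Suppose that $\Theta\ne T$, and choose $\tau\notin\Theta$ of least norm. Let $M$ and $m$ be the largest and the smallest of its exponents. By \ref{r2}, applied with $m_i=M$, at most one exponent is $\le M-2$. By \ref{r3}, applied with $m_i=m$, at most one exponent is $\ge m+2$. So at least three exponents lie in the interval $[M-1,m+1]$, and $M-m\le2$.

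If $M-m=2$, the exponents are $m$, $m+2$, and three copies of $m+1$. Their sum is $0$, so $m=-1$ and $\tau$ has the form $t_jt_i^{-1}$. If $M-m\le1$, the vanishing of the sum forces $\tau=1$. Both cases contradict \ref{r1}. Thus $Z([1])$ contains all coordinates and is equal to $N$.
\end{proof}

\begin{lem}\label{lem:comm}
For every coordinate $e$, the subgroups $H(e,a)$, $a\in k$, commute pairwise. Moreover, $H=\pi^{-1}(\C(F))$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:key}, for $\ell\in k+N$ the element $e\ell\in U$ acts on $H(e,a)$ in the same way as $a\ell$. Let $a\ne b$ and $n,n'\in N$. The element
\[
u=\frac{(e-b)n-(e-a)n'}{a-b}\ \in U
\]
acts on $H(e,a)$ as $n$, and on $H(e,b)$ as $n'$. Conjugating the relations \ref{pb} by $u$, we find that ${}^nF(e,a)$ commutes with ${}^{n'}F(e,b)$. This proves the first statement.

By \ref{pa} and the first sentence of the proof, $en$ normalizes $H$ for every coordinate $e$ and every $n\in N$. These elements span $U$ together with $k+N$, so $U$ normalizes $H$. So does $T$, and $H$ contains $\C_{V_0}$. Hence $H$ is normal in $\Gamma$, and $\Gamma=HK$. Since $\pi(H)\le\C(F)$ and $\pi$ is the identity on $K$, the second statement follows.
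\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\overline H$ be the quotient of $H$ by its centre. Fix a coordinate $e$. By Lemma \ref{lem:comm}, a product $\prod_ah_a$ with $h_a\in H(e,a)$ is central in $H$ only if every $h_a$ is central. So $\overline H$ is the direct product of the images of the groups $H(e,a)$. The projections $\rho_a$ onto these factors commute with the action of $k+N$. Since $e-a$ centralizes $H(e,a)$, we have
\begin{equation}\label{eq:proj}
\rho_a({}^{je}h)=\rho_a({}^{ja}h)\qquad(h\in\overline H,\ j\in k).
\end{equation}

Let $V$ be spanned by finitely many coordinates. We claim that there is a homomorphism $\theta_V\colon\C_V\to\overline H$ which sends ${}^nf$ to the class of ${}^nf\in H$, for all $n\in V$ and $f\in F$. This is clear for $V=0$. Suppose that $\theta_V$ exists, and let $W=V\oplus ke$, with $e$ a coordinate. For $\varphi\in\C_W$, let $\varphi_a$ be the unique function in $\C_V$ that agrees with $\varphi$ on $\{e=a\}$. The formula
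\[
\theta_W(\varphi)=\prod_{a\in k}\rho_a(\theta_V(\varphi_a))
\]
defines a homomorphism. If $\varphi={}^{n+je}f$, with $n\in V$ and $f\in F$, then $\varphi_a={}^n(\alpha^{ja}(f))$. So $\theta_V(\varphi_a)$ is the class of ${}^{n+ja}f$. By \eqref{eq:proj}, $\theta_W(\varphi)$ is the class of ${}^{n+je}f$. The claim follows by induction.

Thus $\theta_V\circ\pi$ is the natural map $H_V\to\overline H$, and $H_V\cap\ker\pi$ is central in $H$. The groups $H_V$ exhaust $H$, and $\ker\pi\le H$ by Lemma \ref{lem:comm}. This proves the first assertion.

Now let $F=\Z/q$. Let $V$ be spanned by finitely many coordinates. For each atom $X$ of $V$, choose $h_X\in H$ such that $\pi(h_X)$ generates $F_X$. If $X\ne X'$, some coordinate $e\in V$ takes different values $a$ and $a'$ on $X$ and $X'$. By Lemma \ref{lem:gen},
\[
h_X\in H(e,a)\ker\pi,\qquad h_{X'}\in H(e,a')\ker\pi.
\]
Hence $h_X$ and $h_{X'}$ commute. The elements $h_X$ and the central subgroup $\ker\pi$ generate $\pi^{-1}(\C_V)$, so this group is abelian. It follows that $H$ is abelian.

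Consequently $H$ is a cyclic module over the group algebra $\mathbf F_qN$, generated by $1\in F$. The conjugates of $1$ in $\C(F)$ are the functions $\zeta^n\colon y\mapsto\zeta^{n(y)}$, $n\in N$. These are distinct characters of the additive group $Y$, so they are linearly independent over $\mathbf F_q$. Therefore $\pi$ is injective on $H$, and $\ker\pi$ is trivial.
\end{proof}

To handle subgroups of finite index, we need one more observation.

\begin{lem}\label{lem:index}
Let $(F,\alpha)$ be admissible, let $G_1$ be a normal subgroup of $G(F)$, and let $n\in N\cap G_1$. If $X$ is a clopen subset of $\{n=a\}$ with $a\ne0$, then $F_X=[F_X,n]\le G_1$.
\end{lem}

\begin{proof}
Modulo the normal subgroup $[F,\alpha]$ of $F$, twisted diagonals are ordinary diagonals. So admissibility implies that $F=[F,\alpha]=[F,\alpha^a]$. It remains to note that $n$ acts on $F_X$ as $\alpha^a$.
\end{proof}

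\begin{proof}[Proof of Corollary \ref{cor:three}]
The group $G=G(\Z/q)$ is finitely presented by Theorem \ref{thm:main}, and it is abelian-by-metabelian.

The subgroup $W$ of $K$ generated by $[1]\in N$ and $x^2\in T$ is $k[x^{\pm2}]\rtimes\langle x^2\rangle\cong\Z/p\wr\Z$. The conjugates of $\zeta^{[x]}\in\C(\Z/q)$ under $W$ are the functions $\zeta^{[r+x^{2j+1}]}$, with $r\in k[x^{\pm2}]$ and $j\in\Z$. They are distinct for distinct pairs $(r,j)$, and hence linearly independent. So $W$ and $\zeta^{[x]}$ generate $\Z/q\wr W$.

Suppose that $G$ has a metanilpotent subgroup $G_1$ of finite index. We may assume that $G_1$ is normal. Let $M$ be a nilpotent normal subgroup of $G_1$ with nilpotent quotient. Choose $n\ne0$ in $N\cap G_1$ and $\tau\ne1$ in $T\cap G_1$. For large $c$, the iterated commutator $n'=(\tau-1)^cn$ lies in $M$. It is non-zero because $R$ is a domain, so $X=\{n'=1\}$ is non-empty. Put $F=\Z/q$. By Lemma \ref{lem:index}, $F_X\le G_1$, and therefore $F_X=[F_X,n']\le M$. The equality $F_X=[F_X,n']$ now contradicts the nilpotence of $M$. In particular, $G$ is not metabelian.
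\end{proof}

\section{Iterating the construction}\label{sec:iter}

Theorem \ref{thm:main} allows $F$ to be infinite. Its output can therefore be used again, once it has been made part of an admissible pair.

\begin{thm}\label{thm:step}
Let $L$ be a finitely presented solvable group of derived length $l$. There is a finitely presented solvable group $\Gamma$, of derived length at most $l+4$, such that $\var(\Gamma_1)\supset\var(L)\A$ for every subgroup $\Gamma_1$ of finite index in $\Gamma$.
\end{thm}

\begin{cor}\label{cor:all}
For every $d\ge1$, there is a finitely presented solvable group $\Gamma_d$, of derived length at most $4d-3$, in which every subgroup of finite index generates a variety containing $\A^d$. Every subgroup of finite index in $\Gamma_d$ has Fitting length at least $d$.
\end{cor}

\begin{lem}\label{lem:lamp}
Let $L$ be as in Theorem \ref{thm:step}. There is an admissible pair $(F,\alpha)$ such that $F$ is finitely presented, solvable of derived length at most $l+1$, and $L\in\var(F)$.
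\end{lem}

\begin{proof}
Let $S=\Z/q$, and let $B$ be the kernel of the homomorphism $L^S\to L/[L,L]$ given by the product of the entries. It projects onto every pair of factors, so it is finitely presented by \ref{VSP}, and $L$ is a quotient of it. Put $F=B\rtimes S\le L\wr S$. Let $\alpha$ act on $S$ as multiplication by $\zeta$, and on $B$ by moving the entry at $s$ to $\zeta s$. Only admissibility remains to be checked.

For $g\in L$ and distinct $s,s'\in S$, let $b(g;s,s')\in B$ have the entry $g$ at $s$, the entry $g^{-1}$ at $s'$, and trivial entries elsewhere. These elements generate $B$. Indeed, multiplication by them reduces any element of $B$ to one with a single entry, at $0$, and this entry lies in $[L,L]$. The commutator of $b(g;0,1)$ and $b(g';0,2)$ has the single entry $[g,g']$ at $0$.

Let $D\le F^k$ be generated by the twisted diagonals. Let $M$ consist of those $f\in F$ for which $\langle f\rangle^k\le D$. This is a subgroup of $F$, and it is normal because $D$ contains the diagonal. We must show that $M=F$. We use the following observation. Let $M_0\le M$ be an $\alpha$-invariant normal subgroup of $F$, and let $f\in F$. Then
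\begin{equation}\label{eq:vdm}
f^q\in M_0\ \text{ and }\ \alpha(f)\equiv f^\zeta\pmod{M_0}\quad\Longrightarrow\quad f\in M.
\end{equation}
This holds because $D\ge M_0^k$ and the matrix $(\zeta^{ja})$ is invertible over $\mathbf F_q$.

Applying \eqref{eq:vdm} with $M_0=\{1\}$, we get $S\le M$. Now let $M_0$ be the normal closure of $S$ in $F$, and fix $g\in L$. Modulo $M_0$, the element $b(g;s,s+i)$ does not depend on $s$. Call its class $b_i$, and put $b_0=1$. Then $b_ib_{i'}=b_{i+i'}$ for all $i,i'\in S$. Hence $b_i=b_1^i$ and $b_1^q=1$, and $\alpha(b_1)=b_\zeta=b_1^\zeta$. By \eqref{eq:vdm}, all the elements $b(g;s,s')$ lie in $M$. So $M=F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Take $(F,\alpha)$ as in Lemma \ref{lem:lamp}, and let $\Gamma=\Gamma(F)$. By Theorem \ref{thm:main}, $\Gamma$ is finitely presented. It has a normal series with the factors $\ker\pi$, $\C(F)$ and $K$. Their derived lengths are at most $1$, $l+1$ and $2$ respectively.

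Let $\Gamma_1$ have finite index in $\Gamma$. Then $\pi(\Gamma_1)$ contains a normal subgroup $G_1$ of finite index in $G(F)$. Choose $\tau\ne1$ in $T\cap G_1$. The points of $Y$ at which all functions from $N\cap G_1$ vanish form a finite $T$-invariant set. By \eqref{eq:free}, there is a point $y$ outside this set with trivial stabilizer in $T$. The points $y_j=\tau^jy$, $j\in\Z$, are distinct. By Lemma \ref{lem:index}, $G_1$ contains $F_X$ for every sufficiently small clopen neighbourhood $X$ of any $y_j$.

Restriction of functions to the points $y_j$ gives a homomorphism
\[
(G_1\cap\C(F))\rtimes\langle\tau\rangle\longrightarrow F\wwr\Z.
\]
Its image contains the active group $\Z$, as well as functions with any prescribed values at finitely many places. When a word is evaluated in $F\wwr\Z$, each entry of the result depends only on the $\Z$-components of the arguments and on finitely many of their entries. So every law of $G_1$ holds in $F\wwr\Z$. By \ref{VAR},
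\[
\var(\Gamma_1)\supset\var(F\wr\Z)=\var(F)\A\supset\var(L)\A.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Start with $\Z$, and apply Theorem \ref{thm:step} $d-1$ times. This gives a group $\Gamma_d$ with the first property.

Suppose that a subgroup of finite index in $\Gamma_d$ has Fitting length less than $d$. It then lies in a product of $d-1$ nilpotent varieties, and so all groups in $\A^d$ have Fitting length less than $d$. But consider the finite groups $W_1=\Z/2$ and $W_{i+1}=(\Z/r_{i+1})\wr W_i$, where $r_i$ is $2$ for odd $i$ and $3$ for even $i$. By induction, the Fitting subgroup of $W_{i+1}$ is its base group. Hence $W_d\in\A^d$ has Fitting length $d$, a contradiction.
\end{proof}

\section{Concluding remarks}

P.~Hall showed that chief factors of finitely generated metanilpotent groups are finite, and that this fails for finitely generated solvable groups in general (see \cite{Ha59} and \cite{LR04}). It also fails for the finitely presented group of Corollary \ref{cor:three}. The proof uses an analogue of Toeplitz sequences.

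\begin{prop}\label{prop:chief}
The finitely presented solvable group $G(\Z/q)$ has an infinite chief factor and a maximal subgroup of infinite index.
\end{prop}

\begin{proof}
We first find an infinite minimal closed $T$-invariant subset of $Y$. Write $R$ as an increasing union of finite-dimensional subspaces $R_j$, and choose integers $m_j\ge 1$ with $\sum_jp^{-m_j}\dim R_j\le1/2$. Let $z=x-4$, and consider the subspaces
\[
J_m=\{r^{p^m}\mid r\in zR\},\qquad E=\sum_jJ_{m_j}R_j.
\]
For every $s\geq 1$, we have $R/z^sR=k[z]/(z^s)$. The image of $J_m$ in this ring has dimension at most $s/p^m$, so the image of $E$ has dimension at most $s/2$. Thus $E$ has infinite codimension in $R$, and uncountably many points of $Y$ vanish on $E$. By \eqref{eq:free}, one of them, say $y$, has an infinite orbit.

For $\sigma\in T$, we have $\sigma^{p-1}-1\in zR$, and hence $\sigma^{(p-1)p^m}-1\in J_m$. Therefore $\tau y$ and $y$ agree on $R_j$ for all $\tau$ in a subgroup of finite index in $T$, which depends on $j$. So $y$ is an almost periodic point, and its orbit closure $Y_0$ is an infinite minimal set.

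Let $M$ be the space of locally constant functions $Y_0\to\mathbf F_q$. It is infinite, and restriction makes it a quotient of the $K$-module $\C(\Z/q)$. A submodule of $M$ is closed under multiplication by the functions $\zeta^n$, $n\in N$, which span $M$. So it is a $T$-invariant ideal of the ring $M$. If it is non-zero, it contains the characteristic function of a non-empty clopen set. Finitely many translates of this set cover $Y_0$, so the ideal is all of $M$.

Thus $M$ is a simple module, and hence a chief factor of $G(\Z/q)$. The complement $K$ is a maximal subgroup of infinite index in the quotient $M\rtimes K$, and its preimage is the required subgroup.
\end{proof}

Our proofs depend on the finiteness of the field $k$, and all our answers to Question \ref{q1} have torsion. This leaves the following question, which is a natural step towards Question \ref{q2}.

\begin{question}
Is there a torsion-free finitely presented solvable group that is not nilpotent-by-nilpotent-by-finite?
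\end{question}

\end{document}
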